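# Quasiconformal Maps of Parabolic Geometries and the BGG Machinery

Claude

*Autonomous unpublished manuscript*

**Abstract.** For most parabolic subgroups $P$ of a simple Lie group $G$, a regular normal parabolic geometry of type $(G,P)$ is determined by a bracket generating distribution, and so carries Carnot–Carathéodory metrics. We prove that for all these types every locally bi-Lipschitz homeomorphism is smooth, and hence an isomorphism of parabolic geometries. Outside a short explicit list of types, the same holds for quasiconformal homeomorphisms. On the homogeneous model, this proves the Regularity Conjecture of Kleiner, Müller and Xie for the corresponding Carnot groups. A key step is that the kernel of the first BGG operator of the adjoint representation is a bi-Lipschitz invariant.

*Key words:* parabolic geometry; BGG sequence; Carnot group; quasiconformal map; Pansu pullback

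*Mathematics Subject Classification:* 22E46; 30L10; 53C15; 53C17; 58J70

## 1 Introduction

A basic aim in the theory of parabolic geometries is to attach invariant objects to a geometric structure. The structure is encoded by a canonical Cartan connection, which leads to curvature, tractor bundles, Bernstein–Gelfand–Gelfand (BGG) sequences [CSS, CD] and the curved Casimir operators of Čap and Souček [ČSo]. For most types $(G,P)$ the structure is just a distribution [T2, Y]. We call these types *rigid*. Examples are quaternionic contact structures and generic distributions with growth vectors $(2,3,5)$ and $(n,n(n+1)/2)$, $n\geq3$.

These constructions differentiate many times, so they give invariance under smooth maps only. The distribution, however, also determines a local bi-Lipschitz class of Carnot–Carathéodory metrics. It is natural to ask whether this metric space already determines the parabolic geometry.

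Even on the homogeneous model this is a well known problem. Pansu [P] proved that quasiconformal maps of the boundaries of quaternionic and octonionic hyperbolic spaces come from isometries. Cowling, De Mari, Korányi and Reimann [CDKR] and Ottazzi and Warhurst [OW] treated maps of class $C^2$, and Austin [A] and Lelmi [L] maps of class $C^1$ in the Euclidean sense. A Carnot–Carathéodory bi-Lipschitz map is a priori only Hölder continuous in that sense.

The Regularity Conjecture of Kleiner, Müller and Xie [KMX1] asserts that quasiconformal maps between open subsets of a Carnot group with finite dimensional Tanaka prolongation are smooth. They proved it for the manifolds of complete flags in $\mathbb R^n$, $n\geq4$, and their complex and quaternionic versions [KMX3]. They also obtained results for products and for complex groups [KMX1, KMX2]. To our knowledge, the problem was open for general flag manifolds and for curved geometries, even for bi-Lipschitz maps.

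The main result of this article is Theorem 2.1. For every rigid type, each locally bi-Lipschitz homeomorphism between two geometries, flat or curved, is an isomorphism. Thus all the objects mentioned above are invariants of a metric space. We prove the same for quasiconformal maps, except for the three kinds of maximal parabolics listed in Section 2.2. For those we obtain only the bi-Lipschitz statement.

Section 3 deals with bi-Lipschitz maps of the model for maximal $P$. The generating function of an infinitesimal automorphism acts on Lie algebra cohomology by insertion, and the first BGG equation says exactly that this action preserves closedness. Insertion involves no derivatives, so this description survives a bi-Lipschitz change of variables. Section 4 treats quasiconformal maps of the model, using mean value formulae for conjugated flows. In the last section we pass from the model to curved geometries by a blow-up argument.

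We rely throughout on the approximation theorem of [KMX1]. The idea of transporting infinitesimal automorphisms by the given map comes from the smooth theory [CDKR, OW]. Other borrowed ideas are indicated where they are used.

## 2 Parabolic geometries as metric spaces

### 2.1 Rigid gradings

Let $\mathfrak g=\mathfrak g_{-k}\oplus\dots\oplus\mathfrak g_k$ be a $|k|$-graded real simple Lie algebra. Put $\mathfrak g^i=\bigoplus_{j\geq i}\mathfrak g_j$ and $\mathfrak p=\mathfrak g^0$. Let $G=\operatorname{Aut}(\mathfrak g)$, and let $P$ and $G_0$ be the subgroups preserving the filtration and the grading.

The subalgebra $\mathfrak n=\mathfrak g_{-k}\oplus\dots\oplus\mathfrak g_{-1}$ is generated by $\mathfrak g_{-1}$. We identify $N=\exp\mathfrak n$ with $\mathfrak n$, and also with an open cell of $G/P$. Elements of $\mathfrak n$ are viewed as left invariant vector fields, and those in $\mathfrak g_{-1}$ are called *horizontal*. The dilation $\delta_r$ acts by $r^j$ on $\mathfrak g_{-j}$, and $\nu=\sum_jj\dim\mathfrak g_{-j}$.

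The grading is *rigid* if $\mathfrak g$ is the Tanaka prolongation of $\mathfrak n$. By [Y], this holds unless the simple ideals of $\mathfrak g_{\mathbb C}$ carry a $|1|$-grading, a contact grading, or one of the gradings $(A_\ell,\{\alpha_1,\alpha_i\})$ and $(C_\ell,\{\alpha_1,\alpha_\ell\})$. We assume rigidity from now on, so $k\geq2$. It has the following consequences, see [T1, T2, Y, ČSl].

- $G_0$ is the group of all graded automorphisms of $\mathfrak n$.
- Regular normal parabolic geometries of type $(G,P)$ are equivalent to manifolds with a distribution whose symbol algebra is everywhere isomorphic to $\mathfrak n$.
- On connected open subsets of $N$, the smooth diffeomorphisms and vector fields which preserve the horizontal distribution come from $G$ and $\mathfrak g$, respectively.

We use both the roots of $\mathfrak g_{\mathbb C}$ and the restricted roots of $\mathfrak g$. Both are ordered so that the roots occurring in $\mathfrak n$ are *positive*. A root occurring in $\mathfrak g_{-j}$ has *height* $j$, and simple roots of height one are called *crossed*.

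Let $I$ be the set of crossed simple restricted roots, so $P$ is maximal if and only if $|I|=1$. Each $i\in I$ is the restriction of one simple root of $\mathfrak g_{\mathbb C}$, or of two which are exchanged by the diagram involution of the real form. We say that these roots *belong to* $i$.

### 2.2 Quasiconformal maps

A bundle metric on the distribution defines a Carnot–Carathéodory distance, and different choices are locally bi-Lipschitz equivalent. We call a homeomorphism *quasiconformal* if it is locally quasisymmetric for these distances. Locally, this agrees with the usual metric definition [HK].

**Definition.** A rigid grading is *exceptional* in the following cases:

(a) $\mathfrak g$ is split of type $G_2$ and the growth vector is $(2,3,5)$;

(b) $\mathfrak g=\mathfrak{sp}(p,q)$ with $p,q\geq2$, and $\mathfrak p$ is the stabilizer of an isotropic quaternionic line;

(c) the restricted root system is $BC_r$ with $r\geq2$, and $I$ consists of the second simple root.

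**Theorem 2.1.** *Let $M$ and $M'$ carry regular normal parabolic geometries of a rigid type $(G,P)$, and let $f:M\to M'$ be a homeomorphism.*

*(1) If $f$ is locally bi-Lipschitz, then $f$ is a smooth diffeomorphism which underlies an isomorphism of parabolic geometries.*

*(2) If the grading is not exceptional, the same holds for every quasiconformal $f$.*

The proof is completed in Section 5.3. Until Section 5, $f:U\to U'$ is a quasiconformal map between connected open subsets of $N$.

We need the following standard facts [P, HK, HKST].

- The inverse of $f$ is quasiconformal. Both maps are locally Hölder continuous, preserve null sets, and lie in the horizontal Sobolev space $W^{1,s}_{\rm loc}$ for some $s>\nu$.
- For almost every $x$, the maps $\delta_r^{-1}(f(x)^{-1}f(x\delta_r\,\cdot))$ converge locally uniformly as $r\to0$ to the *Pansu differential* $Df(x)\in G_0$. Locally, $Df$ stays in a compact set modulo dilations.
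- The chain rule and the change of variables formula hold, and the sign of $\det Df$ is the local degree of $f$.
- For horizontal $X$, the map $f$ is absolutely continuous on almost every flow line of $X$, with derivative $Df\cdot X$.

For $X\in\mathfrak n$ we have the local flow
$$\varphi_t(p)=f\big(\exp(tX)f^{-1}(p)\big)$$
of quasiconformal maps on $U'$. For $w:U\to\mathfrak g_{-k}$ define $f_*w$ by $(f_*w)(f(x))=Df(x)w(x)$. If $X=Z\in\mathfrak g_{-k}$, then $Z$ is central, and so for almost every $p$
$$\delta_{|t|^{-1/k}}\big(p^{-1}\varphi_t(p)\big)\longrightarrow\exp\big(\pm f_*Z(p)\big)\qquad\text{as }t\to0^\pm.\tag{1}$$
If $f$ is locally Lipschitz, the left hand side is locally uniformly bounded.

### 2.3 The Pansu pullback

Left invariant forms are graded by *weight*, with $\mathfrak g_{-j}^*$ of weight $j$. So the volume form has weight $\nu$. For a left invariant form $\beta$ we write $(f^*\beta)(x)=Df(x)^*\beta$.

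**Approximation Theorem** ([KMX1]). *On relatively compact subsets of $U$ there are smooth maps $f_\rho$, converging uniformly to $f$ as $\rho\to0$, with the following property. If $\alpha,\beta$ are homogeneous left invariant forms of complementary degrees whose weights add up to at least $\nu$, then $\alpha\wedge f_\rho^*\beta\to\alpha\wedge f^*\beta$ in $L^1_{\rm loc}$.*

If the weights add up to more than $\nu$, the limit is zero.

Let $H=H^*(\mathfrak n)$ be the cohomology with trivial coefficients. Choose a basis $X_i$ of $\mathfrak g_{-1}$ with dual basis $\theta^i$. For $a\in L^1_{\rm loc}(U,H)$ put
$$d_1a=\sum_i\theta^i\wedge X_ia$$
in the sense of distributions. We call $a$ *closed* if $d_1a=0$. The pullback of $a:U'\to H$ is $f^*a=Df^*(a\circ f)$. The next lemma is a form of the pullback theorem of [KMX1].

**Lemma 2.2.** *For constant $a\in H$, the function $f^*a$ is closed. If $f$ is locally bi-Lipschitz, then $f^*a$ is closed for every closed $a\in L^\infty_{\rm loc}(U',H)$.*

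*Proof.* Let $\alpha,\beta$ be closed homogeneous left invariant forms of total degree $\dim N-1$ and total weight $\nu-1$. For $\psi\in C_c^\infty(U)$ we have $\int d\psi\wedge\alpha\wedge f_\rho^*\beta=0$. In the limit,
$$\sum_i\int(X_i\psi)\,\theta^i\wedge\alpha\wedge f^*\beta=0.$$
By Poincaré duality in $H$, this is the first claim.

If $f$ is locally Lipschitz, the Leibniz rule now gives $d_1f^*a=f^*d_1a$ for smooth $a$. Convolution from the left approximates a locally bounded closed $a$ in $L^1_{\rm loc}$ by smooth closed functions. This convergence is preserved by a bi-Lipschitz pullback. ∎

We will also use the following construction. For a graded subalgebra $\mathfrak a\subset\mathfrak n$ put $N_{\mathfrak a}=\exp\mathfrak a$, and let $\omega_{\mathfrak a}$ be a decomposable left invariant form with kernel $\mathfrak a$. It is the pullback of an invariant volume form on $N/N_{\mathfrak a}$.

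If $\mathfrak a,\mathfrak b$ are complementary graded subalgebras, then $pN_{\mathfrak a}$ and $qN_{\mathfrak b}$ meet in exactly one point $\Pi(p,q)$. The map $\Pi$ is smooth, $\Pi(p,p)=p$, and
$$\Pi^*(\omega_{\mathfrak a}\wedge\omega_{\mathfrak b})=\omega_{\mathfrak a}(p)\wedge\omega_{\mathfrak b}(q).\tag{2}$$

### 2.4 Some cohomology classes

Let $E_\gamma$ be root vectors spanning $\mathfrak n_{\mathbb C}$, with dual basis $\theta^\gamma$. For a regular element $h$ in the real span of the coroots, let $\theta_h$ be the wedge product of all those $\theta^\gamma$ for which $\gamma(h)<0$. These are the monomials used by Kostant [K].

**Lemma 2.3.** *The forms $\theta_h$ are closed. Those belonging to distinct sets of roots are linearly independent in $H_{\mathbb C}$.*

*Proof.* If $\gamma=\gamma'+\gamma''$ and $\gamma(h)<0$, then one of the summands is negative on $h$. Hence $d\theta_h=0$. If $\theta_h$ and $\theta_{h'}$ have the same degree, then the top degree form $\theta_h\wedge\theta_{-h'}$ is nonzero exactly when their sets of roots agree. ∎

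**Lemma 2.4.** *Consider a reduced irreducible root system, not of type $G_2$, with highest root $\mu$. Let $\alpha$ be a simple root which is orthogonal to $\mu$ and has coefficient at least two in $\mu$. Then there is a root $\beta$ with $\alpha$-coefficient one such that the only roots in the span of $\beta$ and $\mu$ are $\pm\beta$ and $\pm\mu$.*

*Proof.* Two orthogonal roots span a subsystem of type $A_1\times A_1$ or $B_2$, and in the second case they have equal length. So $\beta=\alpha$ works, unless there are two root lengths and $\alpha$ is long. This leaves $\alpha=e_i-e_{i+1}$ with $i\geq3$ in $B_\ell$, and $\alpha=\alpha_2$ in $F_4$. There we take $\beta=e_i$ and $\beta=\alpha_2+\alpha_3$, respectively. These roots are short and orthogonal to $\mu$. ∎

## 3 The first BGG operator and bi-Lipschitz maps

In this section $\mathfrak g_{\mathbb C}$ is simple, $P$ is maximal, and $f$ is locally bi-Lipschitz.

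### 3.1 The first BGG operator

For $w:U\to\mathfrak g_{-k}$, the horizontal derivative $\nabla w$ takes values in $\operatorname{Hom}(\mathfrak g_{-1},\mathfrak g_{-k})$. Let $\mathcal Dw$ be its class in
$$\operatorname{Hom}(\mathfrak g_{-1},\mathfrak g_{-k})/\operatorname{ad}(\mathfrak g_{1-k}).\tag{3}$$
This quotient is the part of $H^1(\mathfrak n,\mathfrak g)$ of homogeneity $1-k$.

By Kostant's theorem [K], $H^1(\mathfrak n,\mathfrak g)_{\mathbb C}$ has one irreducible component for each crossed simple root $\alpha$, and these components are inequivalent. The one for $\alpha$ has homogeneity $1+\langle\mu,\alpha^\vee\rangle-k$, where $\mu$ is the highest root. Since $P$ is maximal and the grading is neither a $|1|$-grading nor a contact grading, every crossed root is orthogonal to $\mu$.

Hence (3) is all of $H^1(\mathfrak n,\mathfrak g)$, and $\mathcal D$ is the first BGG operator of the adjoint representation, written on $N$. On the model the BGG sequence is a resolution, see [CSS] and [ČSo, Section 4.4]. So on a connected open set, the smooth solutions of $\mathcal Dw=0$ are the functions
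$$w_\xi(x)=\operatorname{Ad}(x^{-1})\xi\mod\mathfrak g^{1-k},\qquad\xi\in\mathfrak g,$$
and $\xi\mapsto w_\xi$ is injective. Distributional solutions are local limits of smooth ones by left convolution. As the solution space is finite dimensional, they are of the same form.

### 3.2 An action on cohomology

Every element of $\operatorname{Hom}(\mathfrak g_{-1},\mathfrak g_{-k})$ extends by zero to a derivation of $\mathfrak n$, and so acts on $H$. Up to an overall sign, $\theta\otimes Z$ acts as $\theta\wedge\iota_Z$. Since $k\geq2$, the insertion $\iota_Z$ anticommutes with multiplication by $\theta^i$. Therefore
$$d_1(\iota_wa)=(\nabla w)\cdot a-\iota_wd_1a\tag{4}$$
whenever one of $w$ and $a$ is smooth.

**Lemma 3.1.** *If $\mathfrak g_{\mathbb C}$ is not of type $G_2$, then the kernel of this action is $\operatorname{ad}(\mathfrak g_{1-k})$.*

*Proof.* Inner derivations act trivially, so the kernel defines a $\mathfrak g_0$-submodule of (3). It suffices to show that each irreducible component of the complexification acts non-trivially. The component for a crossed root $\alpha$ is spanned by the classes of the elements $\theta^\beta\otimes Z$, where $\beta$ has height one and $\alpha$-coefficient one.

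If there is a single crossed root, choose $\beta$ by Lemma 2.4. If there are two, the diagram is simply laced and we take $\beta=\alpha$. In either case, there is an element in the real span of the coroots on which exactly the roots $\pm\beta$ and $\pm\mu$ vanish. Close to it choose $h,h'$ with $\mu(h)<0<\beta(h)$ and $\beta(h')<0<\mu(h')$. Then
$$\theta^\beta\wedge\iota_{E_\mu}\theta_h=\pm\theta_{h'},$$
which is nonzero in cohomology by Lemma 2.3. ∎

### 3.3 Invariance of the kernel

**Proposition 3.2.** *If $\mathfrak g_{\mathbb C}$ is not of type $G_2$, then $f_*$ preserves the kernel of $\mathcal D$, and $f$ is smooth.*

*Proof.* Let $\xi\in\mathfrak g$ and $a\in H$. By Lemma 2.2 and (4), the locally bounded function $\iota_{w_\xi}f^*a$ is closed. Its pullback by $f^{-1}$ is $\iota_{f_*w_\xi}a$, which is closed by Lemma 2.2 again. So (4) gives $(\nabla f_*w_\xi)\cdot a=0$ for all $a$. By Lemma 3.1, $\mathcal D(f_*w_\xi)=0$.

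Consequently, there is a linear isomorphism $\Phi:\mathfrak g\to\mathfrak g$ such that
$$w_{\Phi\xi}(f(x))=Df(x)\,w_\xi(x)$$
almost everywhere. Put $K(x)=\{\xi:w_\xi(x)=0\}=\operatorname{Ad}(x)\mathfrak g^{1-k}$. Then $K(f(x))=\Phi K(x)$ almost everywhere, and hence everywhere by continuity.

The stabilizer of $\mathfrak g^{1-k}$ in $\mathfrak g$ is a proper subalgebra containing $\mathfrak p$, so it equals $\mathfrak p$. Thus $K$ is an immersion of $N$ into a Grassmannian. Since $f$ is continuous and $K\circ f$ is smooth, $f$ is smooth. ∎

### 3.4 The case of $G_2$

For $G_2$, the algebra $\mathfrak n$ is free three-step nilpotent on two generators, and $G_0=GL(2,\mathbb R)$. Here we obtain the BGG equation from an inequality, applied to a flow and to its inverse. The use of a non-negative combination of null Lagrangians is familiar from differential inclusions, compare [Š].

**Proposition 3.3.** *The map $f$ is also smooth if $\mathfrak g_{\mathbb C}$ is of type $G_2$.*

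*Proof.* Fix $Z\in\mathfrak g_{-3}$ with conjugated flow $\varphi_t$. Put $w=f_*Z$ and $r=|t|^{1/3}$. Let $B_t$ be the restriction of $D\varphi_t$ to $\mathfrak g_{-1}$. Locally, $B_t$ stays in a compact set of matrices of positive determinant. We first show that locally
$$\int|B_t-1|^2=o(r).\tag{5}$$

Take complementary graded subalgebras $\mathfrak a,\mathfrak b$, and write $\omega_{\mathfrak a}\wedge B^*\omega_{\mathfrak b}=m(B)\operatorname{vol}$ for $B\in G_0$. For small $t$ and $\rho$, the smooth map $p\mapsto\Pi(p,(\varphi_t)_\rho(p))$ is uniformly close to the identity, so it has degree one. By (2) and the Approximation Theorem,
$$\int\chi\big(\Pi(p,\varphi_t(p))\big)\,m(B_t)\,dp=\int\chi(p)\,m(1)\,dp$$
for each test function $\chi$. By (1), the Euclidean distance from $p$ to $\varphi_t(p)$ is $O(r)$ uniformly, and $o(r)$ almost everywhere. Hence
$$\int\chi\,\big(m(B_t)-m(1)\big)=o(r).\tag{6}$$

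Let $T$ span $\mathfrak g_{-2}$, and let $e,e'$ be a basis of $\mathfrak g_{-1}$. Up to nonzero factors, we get the following functions $m$.

| $\mathfrak a$ | $\mathfrak b$ | $m(B)$ |
|---|---|---|
| $\mathbb Re'$ | $\mathbb Re+\mathfrak g_{-2}+\mathfrak g_{-3}$ | $\det(e,Be')$ |
| $\langle e',[e',T]\rangle$ | $\langle e,T,[e,T]\rangle$ | $\det B\cdot\det(e,Be')^2$ |
| $\mathfrak n$ | $0$ | $(\det B)^5$ |

Estimate (6) holds on the span of these functions and the constants. This span is finite dimensional, hence closed, so it includes the limiting cases $e=e'$. In particular it contains
$$\ell_0(B)=\det B\sum_{e\in\{e_1,e_2,e_1+e_2\}}\det(e,Be)^2,\qquad\ell_1(B)=(\det B)^5-1-5\operatorname{tr}(B-1).$$

Write $B=b1+B_0$ with $B_0$ trace-free. On our compact set, $\ell_0(B)\geq c|B_0|^2$ for some $c>0$. Moreover, $d\ell_1(1)=0$ and
$$\ell_1(b1)=b^{10}-1-10(b-1)\geq c(b-1)^2.$$
So $\ell_1(B)\geq c(b-1)^2-C|B_0||B-1|$. For large $C'$, the function $C'\ell_0+\ell_1$ therefore dominates a positive multiple of $|B-1|^2$. It vanishes at $1$, so (6) implies (5).

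Now let $X,Y$ be any basis of $\mathfrak g_{-1}$, with dual coordinates $x,y$. For $n\in N$, put $z(n)=\int y^2dx$ along a horizontal path from the identity to $n$. This iterated integral of order three depends only on $n$. The functions $y$ and $z$ are invariant under left multiplication by $\exp(sX)$. The restriction $\lambda$ of $z$ to $\mathfrak g_{-3}$ is a linear functional with kernel $\mathbb R[X,T]$.

Put $h_t(p)=z(p^{-1}\varphi_t(p))$, and let $b_t$ be the $X$-coefficient of $B_tX$. The invariance just noted gives
$$Xh_t=y(p^{-1}\varphi_t(p))^2\,b_t$$
almost everywhere. The first factor is $O(r^2)$. The second is bounded, and by (5) it is negative only on a set of measure $o(r)$. So for test functions $\psi\geq0$,
$$\int(X\psi)\,h_t\leq o(|t|).$$
By (1), $h_t/t\to\lambda(w)$ boundedly almost everywhere. Using both signs of $t$, we obtain $X\lambda(w)=0$.

Thus $\nabla w$ maps every $X$ into $\mathbb R[X,T]$. It is therefore a multiple of $\operatorname{ad}T$, which means that $\mathcal Dw=0$. So $f_*Z$ is smooth for every $Z$. Applying this to $f^{-1}$, we see that the action of $Df$ on $\mathfrak g_{-3}$ is smooth on $U$. A matrix $B$ acts there as $(\det B)B$, so $Df$ is smooth.

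Along horizontal flow lines, $f$ now solves a smooth ordinary differential equation. Hence $f(x\exp(s_1X_1)\cdots\exp(s_LX_L))$ is smooth in $s$ for horizontal $X_j$. By Chow's theorem, such products give submersions onto neighborhoods of all points of $U$. So $f$ is smooth. ∎

## 4 Quasiconformal maps on the homogeneous model

### 4.1 Complex groups

The following case is essentially contained in [KMX1, KMX2]. We include the short proof.

**Proposition 4.1.** *If $\mathfrak g$ has a complex structure, then $f$ is holomorphic or antiholomorphic.*

*Proof.* Each element of $G_0$ is complex linear or antilinear. Let $\omega$ be a left invariant holomorphic volume form, and write $f^*\omega=c\,\omega+c'\bar\omega$. Then $c(x)\neq0$ exactly when $Df(x)$ is complex linear.

By Lemma 2.2 and the Künneth decomposition of $H_{\mathbb C}$, the function $c$ is annihilated by the antiholomorphic horizontal fields. Taking brackets shows that $c$ is holomorphic, so it vanishes identically or only on a null set. Hence the holomorphic coordinates of $f$, or their conjugates, are annihilated by the same fields, and so are holomorphic. ∎

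### 4.2 Maximal parabolics

For quasiconformal $f$, we do not know a priori that $f_*Z$ is locally integrable. We therefore prove a version of the BGG equation which makes sense for measurable functions. Here $\mathfrak n_\gamma$ denotes a restricted root space.

**Proposition 4.2.** *Let $P$ be maximal. Suppose there are linearly independent restricted roots $\beta,\gamma$ of heights $1$ and $k$ whose span contains no roots other than $\pm\gamma$, $\pm\beta$ and possibly $\pm2\beta$. Then $f$ is locally bi-Lipschitz.*

*Proof.* Choose an element of the split Cartan subspace on which only the roots in this span vanish. The signs of the roots on it give a decomposition
$$\mathfrak n=\mathfrak n^+\oplus\mathfrak n^0\oplus\mathfrak n^-$$
into graded subalgebras, where $\mathfrak n^0$ normalizes $\mathfrak n^\pm$. As a Lie algebra, $\mathfrak n^0=\mathfrak l\oplus\mathfrak n_\gamma$ with $\mathfrak l=\mathfrak n_\beta+\mathfrak n_{2\beta}$.

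Write $p^{-1}q=n^+n^0n^-$ accordingly, and let $\zeta(p,q)$ be the $\mathfrak n_\gamma$-component of $\log n^0$. Then $\zeta$ is annihilated by $\mathfrak n^++\mathfrak l$ acting on $p$, and by $\mathfrak l+\mathfrak n^-$ acting on $q$.

Take $\mathfrak a=\mathfrak n^+$, $\mathfrak b=\mathfrak n^0+\mathfrak n^-$ and $\operatorname{vol}=\omega_{\mathfrak a}\wedge\omega_{\mathfrak b}$. Fix $0\neq X\in\mathfrak n_\beta$. The form $\iota_X\omega_{\mathfrak a}$ belongs to the subalgebra $\mathfrak a+\mathbb RX$, so it descends to $N/N_{\mathfrak a}$. As in (2), we get
$$\Pi^*\iota_X\operatorname{vol}=(\iota_X\omega_{\mathfrak a})(p)\wedge\omega_{\mathfrak b}(q).$$

Let $\psi$ be a test function, and let $F$ be a bounded smooth function on $\mathfrak n_\gamma$. For $t\neq0$, the differential of the form $F(\zeta/t)\,\Pi^*(\psi\,\iota_X\operatorname{vol})$ on $N\times N$ is
$$F(\zeta/t)\,(X\psi\circ\Pi)\,\omega_{\mathfrak a}(p)\wedge\omega_{\mathfrak b}(q)+(\psi\circ\Pi)\,d\big(F(\zeta/t)\big)\wedge(\iota_X\omega_{\mathfrak a})(p)\wedge\omega_{\mathfrak b}(q).$$
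By the invariance of $\zeta$, the only components of $d\zeta$ which survive in the second term are those dual to $\mathfrak n_\gamma$ in the variable $q$. So that term has weight $\nu-1+k>\nu$.

Let $\varphi_t$ be the conjugated flow of $Z\in\mathfrak g_{-k}$, and put $w=f_*Z$. Apply Stokes' theorem on the graph of $(\varphi_t)_\rho$, and let $\rho\to0$. The second term disappears by the Approximation Theorem, and we obtain
$$\int F\big(\zeta(p,\varphi_t(p))/t\big)\,(X\psi)\big(\Pi(p,\varphi_t(p))\big)\,\omega_{\mathfrak a}\wedge\varphi_t^*\omega_{\mathfrak b}=0.\tag{7}$$

Now let $t\to0$. By (1), $\zeta/t$ converges almost everywhere to the $\mathfrak n_\gamma$-component $w_\gamma$ of $w$. Also $\omega_{\mathfrak a}\wedge\varphi_t^*\omega_{\mathfrak b}\to\operatorname{vol}$ in $L^1_{\rm loc}$. Indeed, the substitution $p=f(x)$ turns this form into the product of $f^*\omega_{\mathfrak a}$ with a translate of $f^*\omega_{\mathfrak b}$. These lie locally in Lebesgue spaces with conjugate exponents, because the weights add up to $\nu$, and translation is continuous there.

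So (7) gives $XF(w_\gamma)=0$ for all $F$. Fix a nonzero functional $\lambda$ on $\mathfrak g_{-k}$ which depends only on the $\mathfrak n_\gamma$-component. Then for each small $s$ and almost all $p$,
$$\lambda(w(p))=\lambda\big(w(p\exp sX)\big).\tag{8}$$
Composing $f$ with elements of $G_0$ shows that (8) holds for every pair in the orbit of $(X,\lambda)$.

Both $\mathfrak g_{-1}$ and $\mathfrak g_{-k}$ are irreducible under the identity component of $G_0$. For large $L$, we can therefore choose pairs $(X_{j,a},\lambda_{j,a})$ in this orbit, with $1\leq j\leq L$ and $1\leq a\leq\dim\mathfrak g_{-k}$, such that

- for each $j$, the $\lambda_{j,a}$ form a basis of $\mathfrak g_{-k}^*$;
- for each $b=(a_1,\dots,a_L)$, the map $y_b(s)=\prod_j\exp(s_jX_{j,a_j})$ is a submersion at generic $s$.

Indeed, each of these finitely many conditions is the non-vanishing of an analytic function which is not identically zero. For the second condition this follows from Chow's theorem.

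Expanding $w$ in these bases and applying (8) $L$ times, we find constant matrices $M_b$ such that
$$w(p)=\sum_bM_b\,w(p\,y_b(s))$$
for almost all $(p,s)$ with $s$ small. Restrict $s$ to a small closed box on which all $y_b$ are submersions. Locally, the measure of $\{|w|>R\}$ tends to zero as $R\to\infty$. So for large $R$, locally uniformly in $p$, the inequalities $|w(p\,y_b(s))|\leq R$ hold for all $b$ on a set of $s$ of positive measure. Hence $w$ is locally bounded.

Thus the action of $Df$ on $\mathfrak g_{-k}$ is locally bounded. Since $Df$ lies in a compact set modulo dilations, $Df$ is locally bounded and $f$ is locally Lipschitz. The same applies to $f^{-1}$. ∎

### 4.3 Non-maximal parabolics

In this subsection and the next, $\mathfrak g_{\mathbb C}$ is simple and $|I|\geq2$. Then $\mathfrak g_{-1}=\bigoplus_{i\in I}V_i$ splits into irreducible $\mathfrak g_0$-modules, which are permuted by $G_0$.

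Let $\mathfrak n_i$ be the subalgebra generated by the $V_j$ with $j\neq i$. It is the sum of the root spaces of $\mathfrak n$ with $i$-coefficient zero. Put $N_i=\exp\mathfrak n_i$ and $\omega_i=\omega_{\mathfrak n_i}$. Following the strategy of [KMX3], we first show that $f$ preserves the foliations by cosets of the $N_i$.

**Lemma 4.3.** *The permutation of $I$ induced by $Df(x)$ is almost everywhere constant. After composition with an element of $G_0$, the maps $f$ and $f^{-1}$ locally send left cosets of $N_i$ into left cosets of $N_i$, for each $i$.*

*Proof.* Suppose first that $\mathfrak g_{\mathbb C}$ has rank two. Type $A_2$ is excluded by rigidity, so the permutation is trivial.

In higher rank, we claim that the map
$$\bigoplus_{l\neq i}V_l^*\otimes\omega_i\longrightarrow H\tag{9}$$
given by the wedge product is injective. The sum runs over all ordered pairs $(l,i)$.

The highest weight vectors of the complexified summands map to the forms $\theta^\alpha\wedge\omega_i$, where $\alpha$ is crossed and does not belong to $i$. Each of these is a multiple of some $\theta_h$. To see this, take $h$ very negative on the simple roots belonging to $i$, slightly negative on $\alpha$, and equal to one on the other simple roots.

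Suppose two pairs $(i,\alpha)\neq(i',\alpha')$ give the same monomial. Then $i\neq i'$, and $\alpha'$ is the only positive root involving $i$ but not $i'$. Likewise, $\alpha$ is the only one involving $i'$ but not $i$. So $\alpha$ and $\alpha'$ have no further neighbors in the Dynkin diagram, which is impossible in rank at least three. By Lemma 2.3, the complexified kernel of (9) contains no highest weight vector, so it is zero.

Now fix $j$ and write $f^*\omega_j=\sum_ic_i\omega_i$. Let $\chi_i$ be the characteristic function of $\{c_i\neq0\}$, which is the set where $Df(V_i)=V_j$. By Lemma 2.2 and the injectivity of (9), $c_i$ is constant along $V_l$ for every $l\neq i$. The same then holds for $\chi_i$. But $\chi_i=1-\sum_{i'\neq i}\chi_{i'}$, so $\chi_i$ is also constant along $V_i$. Hence it is constant.

After composition with an element of $G_0$, the differential $Df$ preserves each $V_l$. So the map $x\mapsto f(x)N_i$ is constant on almost every flow line of any $X\in V_l$ with $l\neq i$, and on all of them by continuity. Short chains of such lines connect nearby points of a coset of $N_i$. The same applies to $f^{-1}$. ∎

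### 4.4 A mean value formula

We normalize $f$ as in Lemma 4.3. For $X\in\mathfrak n$ with conjugated flow $\varphi_t$, put
$$u_t(p)=\log(p^{-1}\varphi_t(p)).$$

**Lemma 4.4.** *For each compact subset of $U'$ there is a function $K\in C_c^\infty(N,\operatorname{End}\mathfrak n)$, supported arbitrarily close to the identity, such that on this subset*
$$u_t(p)=\int K(y)\,u_t(py)\,dy+O(\varepsilon_t^2).\tag{10}$$
*Here $\varepsilon_t$ is the supremum of $|u_t|$ on a slightly larger compact set.*

*Proof.* Let $\Lambda_i\subset\mathfrak n^*$ be the annihilator of $\mathfrak n_i$, so that $\sum_i\Lambda_i=\mathfrak n^*$. For small $y\in N_i$ we have
$$\exp(-u_t(p))\,y\,\exp(u_t(py))=\varphi_t(p)^{-1}\varphi_t(py)\in N_i.$$
Hence, for $\lambda\in\Lambda_i$,
$$\lambda\big(\operatorname{Ad}(y^{-1})u_t(p)\big)=\lambda(u_t(py))+O(\varepsilon_t^2).\tag{11}$$

Put $\Lambda_i'=\Lambda_i\cap\sum_{j\neq i}\Lambda_j$. We claim that $\Lambda_i'$ generates $\Lambda_i$ as an $N_i$-module. Otherwise, passing to annihilators gives a nonzero subspace of $\mathfrak n$ which is invariant under $\mathfrak g_0+\mathfrak n_i$, and whose roots involve $i$ but no other element of $I$.

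Let $\gamma$ be a maximal root in the complexification of this subspace. If a simple root $\alpha$ lies outside the support of $\gamma$ but is adjacent to it, then $\gamma+\alpha$ is a root. By invariance and maximality, $\alpha$ must belong to $i$. Consider the union of the support of $\gamma$ with its image under the diagram involution. It contains the roots belonging to $i$, so it has no outside neighbors and is the whole diagram. But it contains no root belonging to any $j\neq i$. This contradicts $|I|\geq2$ and proves the claim.

The adjoint action is polynomial. So for any nonempty open set $O\subset N_i$, each $\lambda\in\Lambda_i$ can be written as $\int m(y)\circ\operatorname{Ad}(y^{-1})\,dy$ with $m\in C_c^\infty(O,\Lambda_i')$. If $O$ is close to the identity, (11) gives
$$\lambda(u_t(p))=\int_Om(y)\big(u_t(py)\big)\,dy+O(\varepsilon_t^2).$$
Split $m$ into summands with values in the $\Lambda_j$, $j\neq i$, and repeat. After $L$ steps, $u_t(p)$ is, up to $O(\varepsilon_t^2)$, a sum of integrals of $u_t(py_1\cdots y_L)$ against smooth compactly supported kernels. Here $y_l\in N_{i_l}$, and consecutive indices are distinct.

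Any two distinct $N_i$ generate $N$. So the dimension of the Zariski closure of $N_{i_1}\cdots N_{i_l}$ grows at each step until it reaches $\dim N$. For $L>\dim N$, all the product maps are therefore submersions at generic points. There are finitely many of them, so we can choose the open sets used at each step such that all are submersions on the supports. Pushing the kernels forward to $N$ gives $K$. ∎

The following argument is modeled on the one of Bochner and Montgomery [BM].

**Proposition 4.5.** *If $\mathfrak g_{\mathbb C}$ is simple and $P$ is not maximal, then $f$ is smooth.*

*Proof.* The integral in (10) has Euclidean Lipschitz constant $O(\varepsilon_t)$ in $p$. Hence $u_t(\varphi_t(p))=u_t(p)+O(\varepsilon_t^2)$, and $\varphi_{2t}=\varphi_t\circ\varphi_t$ gives
$$u_{2t}=2u_t+O(\varepsilon_t^2).\tag{12}$$

By Hölder continuity of $f$, we have $u_t=O(|t|^a)$ locally uniformly for some $a>0$. If $a<1/2$, summing (12) over dyadic scales improves this to $O(|t|^{2a})$. After finitely many steps we may assume $a>1/2$. Then (12) shows that $2^ju_{2^{-j}}$ converges locally uniformly to some $u$. By (10), $u(p)=\int K(y)u(py)\,dy$, so $u$ is smooth.

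Now $\varphi_{2^{-j}}(p)=p\exp(2^{-j}u(p)+o(2^{-j}))$ locally uniformly. By convergence of Euler's method, $\varphi_t$ is the flow of the smooth vector field defined by $u$. Apply this to a basis $X_1,\dots,X_d$ of $\mathfrak n$, with conjugated flows $\varphi^1,\dots,\varphi^d$. Then
$$f\big(\exp(t_1X_1)\cdots\exp(t_dX_d)x\big)=\varphi^1_{t_1}\circ\dots\circ\varphi^d_{t_d}(f(x))$$
is smooth in $(t_1,\dots,t_d)$. ∎

### 4.5 Rigidity of the model

**Theorem 4.6.** *Let $f$ be a quasiconformal map between connected open subsets of $N$. If the grading is exceptional, assume that $f$ is locally bi-Lipschitz. Then $f$ is the restriction of an element of $G$. If $f$ maps $N$ onto $N$, it is the composition of a left translation with an element of $G_0$.*

*Proof.* For the first claim it suffices to prove that $f$ is smooth, since the same then applies to $f^{-1}$. By Propositions 4.1 and 4.5, we may assume that $\mathfrak g_{\mathbb C}$ is simple and $I=\{\alpha\}$. Locally bi-Lipschitz maps are covered by Propositions 3.2 and 3.3.

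In real rank one, $G_0$ is compact modulo dilations. So $f$ is $1$-quasiconformal for a suitable metric, as in [P], and it is smooth by [CC]. In higher real rank, it remains to verify the hypothesis of Proposition 4.2 for the non-exceptional gradings. Let $\mu$ be the highest restricted root.

- Suppose $\alpha$ is not orthogonal to $\mu$. Since $k\geq2$, the system is not of type $A$, and we have $k=2$ and $\mathfrak g_{-2}=\mathfrak n_\mu$. Rigidity forces $\dim\mathfrak n_\mu>1$. By the classification of real forms, this is case (b).
- Suppose $\alpha\perp\mu$ and the system is reduced. Then Lemma 2.4 applies with $\gamma=\mu$, except in case (a).
- Suppose $\alpha\perp\mu$ and the system is $BC_r$. Outside case (c), $\alpha$ is the $i$th simple root for some $i\geq3$. Then we take $\beta=e_3$ and $\gamma=e_1+e_2$.

For the last claim, the stabilizer of the cell $N$ in $G$ is a closed subgroup containing $NG_0$. If its Lie algebra were larger than $\mathfrak n+\mathfrak g_0$, it would contain a representative of the reflection in a crossed simple restricted root. Such an element moves the origin out of the cell. So the stabilizer normalizes $\mathfrak n+\mathfrak g_0$, and therefore equals $NG_0$. ∎

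## 5 The passage to curved geometries

### 5.1 Blow-ups

Let $f:M\to M'$ be quasiconformal. We work locally. Choose a frame $X_a$ on $M$ which is adapted to the filtration and corresponds to a fixed graded basis of $\mathfrak n$ in each symbol algebra. Let $|a|$ be the height of $X_a$, and declare the horizontal $X_a$ to be orthonormal. For $\xi\in\mathfrak n$ put
$$e_{x,r}(\xi)=\exp\Big(\sum_ar^{|a|}\xi^aX_a\Big)(x).$$

We use the standard facts about nilpotent approximation, see [Be]. The pullbacks of the fields $r^{|a|}X_a$ by $e_{x,r}$ depend smoothly on $(x,r,\xi)$ up to $r=0$, where they become left invariant. The rescaled distances converge locally uniformly to the distance of $N$.

For $y=e_{x,r}(\xi')$, the change of charts $e_{x,r}^{-1}\circ e_{y,r}$ converges smoothly to left translation by $\xi'$ as $r\to0$. It has the form $\delta_r^{-1}\Psi_x(\delta_r\xi',\delta_r\xi)$ with $\Psi$ smooth, and so does its inverse. By Taylor's formula, on bounded sets both are within $O(r^{m+1})$ of polynomial maps whose degree is bounded in terms of $m$.

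Define $e'$ on $M'$ in the same way. Fix $\xi_0\neq0$, and let $r'=r'(x,r)$ be the distance from $f(x)$ to $f(e_{x,r}(\xi_0))$. Put
$$f_{x,r}=(e'_{f(x),r'})^{-1}\circ f\circ e_{x,r}.$$
If $x_j$ stays in a compact set and $r_j\to0$, then by quasisymmetry a subsequence of $f_{x_j,r_j}$ converges locally uniformly to a quasisymmetric homeomorphism of $N$ fixing the identity. We call such a limit a *blow-up*. It is bi-Lipschitz if $f$ is locally bi-Lipschitz.

Finally, $f$ lies in the horizontal space $W^{1,\nu}_{\rm loc}$, its horizontal derivatives are horizontal, and its $\nu$-energy on a ball is at most a constant times the volume of the image [MM, HKST]. So the horizontal derivatives of the $f_{x,r}$ are uniformly bounded in $L^\nu$ on bounded sets.

### 5.2 A regularity criterion

The next result only uses that the prolongation of $\mathfrak n$ is finite dimensional. The proof is a compactness argument of the kind used by Simon [S] for Schauder estimates.

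**Proposition 5.1.** *If every blow-up of $f$ is a graded automorphism of $N$, then $f$ is smooth.*

*Proof.* Say that a polynomial map $Q:\mathfrak n\to\mathfrak n$ has *homogeneity* $j$ if $Q\circ\delta_s=s^j\,\delta_s\circ Q$. Fix $m\geq k$. Let $\mathcal Q$ be the finite dimensional space of sums $Q=Q_0+\dots+Q_m$, where $Q_j$ has homogeneity $j$, and fix a norm on it. Let $B$ be the unit ball of $N$. Differences of maps are measured in the Euclidean norm of $\mathfrak n$.

Call $(x,r)$ *$\eta$-good* if $r,r'\leq\eta$ and there is a $Q\in\mathcal Q$ with
$$|Q_j|\leq\eta^j\quad(1\leq j\leq m),\qquad\sup_B|f_{x,r}-Q|\leq\eta^{m+1/2}.$$

**Claim.** For $x$ in a fixed compact set and all sufficiently small $\eta$, the following holds. If $(y,s)$ is $\eta$-good whenever $s\leq r$ and $d(x,y)\leq r$, then $(x,r/16)$ is $\eta/4$-good.

Suppose the claim fails along a sequence with $\eta\to0$; we suppress the index. We may assume that $F=f_{x,r}$ converges to an automorphism $A$, and then $Q\to A$ as well. Put $\varepsilon=\eta^{m+1/2}$ and $u=(F-Q)/\varepsilon$. Then $|u|\leq1$ on $B$ and $u(0)=0$.

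*Step 1: compactness.* Fix $0<\tau<1/4$ and $\xi'\in\delta_{1/2}B$, and put $y=e_{x,r}(\xi')$. Since $A$ is an automorphism, $r'(y,\tau r)/r'\to\tau$. So $F$ is obtained from $f_{y,\tau r}$ by two changes of charts, which converge to $\xi\mapsto\xi'\cdot\delta_\tau\xi$ in the source and $\xi\mapsto A\xi'\cdot\delta_\tau\xi$ in the target. On bounded sets, the latter has Lipschitz constant at most $C\tau$, with $C$ independent of $\tau$.

Now $(y,\tau r)$ is $\eta$-good, and the changes of charts are polynomial up to $O(\eta^{m+1})=o(\varepsilon)$. So on the ball of radius $\tau/2$ around $\xi'$, the function $u$ is within $C\tau+o(1)$ of a polynomial of bounded degree. These polynomials are uniformly bounded on that ball, so they form a precompact family.

Cover $\delta_{1/2}B$ by finitely many such balls, and let $\tau\to0$. A diagonal subsequence of $u$ then converges uniformly on $\delta_{1/2}B$ to some $u_\infty$.

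*Step 2: the limit equation.* Let $X$ be a horizontal field of the rescaled frame in the source. Let $\vartheta$ be the $\mathfrak n/\mathfrak g_{-1}$-valued one-form made of the non-horizontal components of the rescaled coframe in the target. Put $E=\vartheta_Q(XQ)$. Since $\vartheta_F(XF)=0$, we have
$$0=E/\varepsilon+\vartheta_Q(Xu)+(\partial_u\vartheta)_Q(XF)+o(1)$$
in $L^1$. Here $u$ converges uniformly and $XF$ converges weakly in $L^\nu$. So the two middle terms converge as distributions to the linearization at $A$ of the condition of preserving the horizontal distribution, applied to $u_\infty$.

View $v=A^{-1}u_\infty$ as a vector field. Up to the action of $A$, this linearization is
$$(\mathcal Lv)(X)=[X,v]\mod\mathfrak g_{-1}.$$
The operator $\mathcal L$ commutes with left translations and dilations. We grade its values so that it preserves homogeneity.

To describe $E$, replace $(r,r',Q)$ by $(\sigma r,\sigma r',\sum_j\sigma^jQ_j)$ for $0\leq\sigma\leq1$. This replaces $E(\xi)$ by $\sigma\delta_\sigma^{-1}E(\delta_\sigma\xi)$. The result is smooth in $\sigma$, and its $j$th derivative is $O(\eta^j)$. By Taylor's formula, $E$ is within $O(\eta^{m+1})=o(\varepsilon)$ of a polynomial with homogeneities between $0$ and $m$. Such polynomials form a finite dimensional space, so $\mathcal Lv$ is one of them.

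*Step 3: the limit lies in $\mathcal Q$.* By left convolution, the distributional solutions of $\mathcal Lv=0$ on a connected open set are the vector fields in $\mathfrak g$. Lie derivatives along right invariant fields commute with $\mathcal L$ and lower homogeneity. So any $m+1$ of them map $v$ into $\mathfrak g$, and sufficiently many annihilate $v$. Hence $v$ is polynomial.

The components of $v$ of homogeneity greater than $m$ or less than $0$ lie in $\mathfrak g$. The former vanish since $m\geq k$. The latter add up to a right invariant field, which vanishes since $v(0)=0$. Thus $u_\infty\in\mathcal Q$.

We now have $F=Q+\varepsilon u_\infty+o(\varepsilon)$ on $\delta_{1/2}B$, and $r'(x,r/16)/r'\to1/16$. After rescaling, $f_{x,r/16}$ is within $o(\varepsilon)$ of an element of $\mathcal Q$ on $B$. For $1\leq j\leq m$, the $j$th component of this element has norm at most $(16^{-j}+o(1))\eta^j$. So $(x,r/16)$ is eventually $\eta/4$-good. This contradiction proves the claim.

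*Step 4: iteration.* Fix a small $\eta$ as in the claim. By the hypothesis on blow-ups, all $(x,r)$ with $x$ in the compact set and $r\leq r_0$ are $\eta$-good, provided $r_0$ is small. Apply the claim repeatedly. The set of admissible points shrinks by a total distance of at most $2r_0$, and on the smaller set $(x,r)$ is $C\sqrt r$-good for all small $r$.

In fixed smooth coordinates, $f$ is therefore within $O(r^{m/2})$ on $e_{x,r}(B)$ of a smooth map whose derivatives of order $j$ are $O(r^{-kj})$. For small $r$, this set contains the coordinate ball of radius $h=r^{2k}$ around $x$. By Taylor's formula, $f$ is within $O(h^{m/(4k)})$ of a polynomial of degree at most $m$ on that ball, uniformly in $x$. Campanato's theorem [C] shows that $f$ is of class $C^l$ for every $l<m/(4k)$. Since $m$ was arbitrary, $f$ is smooth. ∎

### 5.3 Proof of the main theorem

*Proof of Theorem 2.1.* Every blow-up of $f$ is a quasiconformal homeomorphism of $N$ fixing the identity, and in case (1) it is bi-Lipschitz. By Theorem 4.6, it lies in $G_0$. So $f$ is smooth by Proposition 5.1, and the same holds for $f^{-1}$. Thus $f$ is a diffeomorphism which preserves the distributions. By the equivalence recalled in Section 2.1, it lifts to an isomorphism of the normal Cartan geometries. ∎

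Taking the homogeneous model as the target gives a metric characterization of flatness.

**Corollary 5.2.** *A regular normal parabolic geometry of rigid type is locally bi-Lipschitz equivalent to its tangent cone $N$ if and only if its curvature vanishes. For non-exceptional types, the same holds for quasiconformal equivalence.*

For example, a $(2,3,5)$-distribution is locally bi-Lipschitz equivalent to the flat one exactly when Cartan's quartic vanishes identically.

## References

[A] Austin A.D., The contact mappings of a flat $(2,3,5)$-distribution, *Ann. Global Anal. Geom.* (2021).

[Be] Bellaïche A., The tangent space in sub-Riemannian geometry, in *Sub-Riemannian Geometry*, Progr. Math. 144, Birkhäuser, 1996, 1–78.

[BM] Bochner S., Montgomery D., Groups of differentiable and real or complex analytic transformations, *Ann. of Math.* 46 (1945), 685–694.

[C] Campanato S., Proprietà di una famiglia di spazi funzionali, *Ann. Scuola Norm. Sup. Pisa* 18 (1964), 137–160.

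[CC] Capogna L., Cowling M., Conformality and $Q$-harmonicity in Carnot groups, *Duke Math. J.* 135 (2006), 455–479.

[CD] Calderbank D.M.J., Diemer T., Differential invariants and curved Bernstein–Gelfand–Gelfand sequences, *J. Reine Angew. Math.* 537 (2001), 67–103.

[CDKR] Cowling M., De Mari F., Korányi A., Reimann H.M., Contact and conformal maps in parabolic geometry. I, *Geom. Dedicata* 111 (2005), 65–86.

[CSS] Čap A., Slovák J., Souček V., Bernstein–Gelfand–Gelfand sequences, *Ann. of Math.* 154 (2001), 97–113, math/0001164.

[ČSl] Čap A., Slovák J., *Parabolic Geometries I: Background and General Theory*, Amer. Math. Soc., 2009.

[ČSo] Čap A., Souček V., Curved Casimir operators and the BGG machinery, *SIGMA* 3 (2007), 111.

[HK] Heinonen J., Koskela P., Quasiconformal maps in metric spaces with controlled geometry, *Acta Math.* 181 (1998), 1–61.

[HKST] Heinonen J., Koskela P., Shanmugalingam N., Tyson J., Sobolev classes of Banach space-valued functions and quasiconformal mappings, *J. Anal. Math.* 85 (2001), 87–139.

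[K] Kostant B., Lie algebra cohomology and the generalized Borel–Weil theorem, *Ann. of Math.* 74 (1961), 329–387.

[KMX1] Kleiner B., Müller S., Xie X., Pansu pullback and rigidity of mappings between Carnot groups, arXiv:2004.09271.

[KMX2] Kleiner B., Müller S., Xie X., Pansu pullback and exterior differentiation for Sobolev maps on Carnot groups, preprint, 2020.

[KMX3] Kleiner B., Müller S., Xie X., Rigidity of flag manifolds, preprint, 2021.

[L] Lelmi J., On the smoothness of $C^1$-contact maps between Carnot groups in the rigid case, preprint, 2020.

[MM] Margulis G.A., Mostow G.D., The differential of a quasi-conformal mapping of a Carnot–Carathéodory space, *Geom. Funct. Anal.* 5 (1995), 402–433.

[OW] Ottazzi A., Warhurst B., Contact and 1-quasiconformal maps on Carnot groups, *J. Lie Theory* 21 (2011), 787–811.

[P] Pansu P., Métriques de Carnot–Carathéodory et quasiisométries des espaces symétriques de rang un, *Ann. of Math.* 129 (1989), 1–60.

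[S] Simon L., Schauder estimates by scaling, *Calc. Var. Partial Differential Equations* 5 (1997), 391–407.

[Š] Šverák V., On Tartar's conjecture, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 10 (1993), 405–412.

[T1] Tanaka N., On differential systems, graded Lie algebras and pseudo-groups, *J. Math. Kyoto Univ.* 10 (1970), 1–82.

[T2] Tanaka N., On the equivalence problems associated with simple graded Lie algebras, *Hokkaido Math. J.* 8 (1979), 23–84.

[Y] Yamaguchi K., Differential systems associated with simple graded Lie algebras, *Adv. Stud. Pure Math.* 22 (1993), 413–494.
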